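\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumitem,fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{const}[theorem]{Construction}
\newtheorem*{maintheoremintro*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\AU}{AU}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\disc}{disc}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\qf}[1]{\langle #1\rangle}

\title[Dimensions of anisotropic universal forms]{On possible dimensions of anisotropic universal quadratic forms}
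\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which sets occur as the set of dimensions of anisotropic universal quadratic forms over a field of characteristic $\ne 2$, and with which $u$-invariants. In particular, for each positive integer $n\ne 3,5$ some field has such forms in dimension $n$ and in no other dimension. We also find all pairs formed by the $m$-invariant and the $u$-invariant of a field.
\end{abstract}

\maketitle

\section*{Introduction}

Two invariants of a field $F$ of characteristic $\ne2$ are governed by its anisotropic universal quadratic forms. Following \cite{cas23}, let $\AU(F)$ be the set of dimensions of these forms. The \textit{$m$-invariant} $m(F)$ of Gesqui\`ere and Van Geel \cite{gvg} is the least element of $\AU(F)$, or $\infty$ if this set is empty. The \textit{$u$-invariant} $u(F)$, the supremum of the dimensions of anisotropic forms over $F$, is the greatest element of $\AU(F)$ whenever $u(F)<\infty$. In this article we ask for the possible values of the whole set $\AU(F)$, together with $u(F)$.

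Most earlier work concerns the two ends of this set. It is classical that $u(F)\ne3,5,7$. Merkurjev \cite{merkurjev} realized all even $u$-invariants, Izhboldin \cite{izh} the value $9$, and Vishik \cite{vis09} the values $2^r+1$ with $r\ge3$. Recently Karpenko \cite{kar11,karany} realized all values not of the form $2^r-1$ or $2^r-3$. At the other end, $m(F)\neq 3,5$, and $m(F)\le 2^r\le u(F)$ for some $r$ when $u(F)$ is finite \cite{gvg}. There are fields with $m(F)=2$ and $u(F)=2n$ \cite[Example~2.10]{gvg}, and with $m(F)=6$ \cite[Proposition~4.3]{hof94}. Cassady \cite{cas25} proved that every positive integer $n\ne3,5$ is an $m$-invariant, and that for $n>1$ the $u$-invariant can be taken to be the least power of two that is $\ge n$. Chapman and McKinnie \cite{cm} treat the $m$-invariant in characteristic $2$. The set $\AU(F)$ itself was computed in \cite{cas23} for a class of semi-global fields.

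Our main result is a complete classification (see Proposition \ref{necessity} and Theorems \ref{above} and \ref{below}).

\begin{maintheoremintro*}
Let $S$ be a set of positive integers and let $u$ be a positive integer or $\infty$. There is a field $F$ of characteristic $\ne2$ with $\AU(F)=S$ and $u(F)=u$ if and only if one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $u=\infty$, and $S$ contains none of $1,3,5$.
\item $u=\max S$, and $S$ is one of $\{1\}$, $\{2\}$, $\{4\}$, $\{2,4\}$, $\{4,6\}$, $\{2,4,6\}$.
\item $S$ is finite, $u=\max S$, and $S$ contains $2^r$ for some $r\ge3$ but none of $1,3,5$.
\end{enumerate}
The field $F$ can be chosen to contain any given field of characteristic $0$.
\end{maintheoremintro*}

The theorem of \cite{cas25} follows by taking least elements. We do not address realization in a prescribed positive characteristic.

The fields are built with Merkurjev's towers of function fields, as in \cite{hof94,cas25}. The main difficulty is to remove the dimensions between $2^r$ and a finite $u$. For this we must make many forms isotropic while keeping \textit{larger} forms anisotropic, which is made possible by an isotropy theorem (Theorem \ref{key}). Its proof uses a version of algebraic cobordism of height two. The use of cobordism to descend cycles from the function field of a quadric is due to Vishik \cite{vis07,vis09}. Lavrenov and Sechin \cite{ls} showed that rational classes in the second Morava K-theory modulo $2$ do not change over function fields of forms of dimension $\ge9$, and Step 1 of our proof is an integral relative of this fact. Clifford algebras of large index also play a role in Karpenko's work \cite{kar11,karany}. We do not use the results on odd $u$-invariants quoted above.

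Section \ref{background} fixes notation and states the results we quote. Section \ref{preliminaries} introduces a class of anisotropic forms that we call robust, and Section \ref{isotropy} studies them over function fields of quadrics. Section \ref{construction section} gives two ways of building fields, which are used in Section \ref{proof} to prove the Main Theorem. Section \ref{examples} contains consequences and examples.

\section{Background and notation}\label{background}

Fields have characteristic $\ne2$ and quadratic forms are regular. Our general references are \cite{lam,ekm}. We write $L(p)$ for the function field of a form $p$ over $L$, and $i_1(p)$ for the Witt index of $p_{L(p)}$ when $p$ is anisotropic. The index $\ind q$ is that of the even Clifford algebra $C_0(q)$ if $\dim q$ is odd, and that of the Clifford algebra $C(q)$ otherwise. If $q\in I^2(L)$, then $C_0(q)\cong C\times C$ with $C$ central simple of index $\ind q$. Algebra homomorphisms are unital, and $T,T_j$ denote indeterminates.

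\begin{theorem}\label{classical}
Let $p$ be a form over $L$ with $\dim p\geq3$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item \textup{(\cite{merkurjev}, \cite[\S30]{ekm})} A central division $L$-algebra $D$ remains a division algebra over $L(p)$ unless there is a homomorphism $C_0(p)\to D$. In any case the index drops by at most a factor $2$. In particular, if $\dim p\ge2s+1$, then indices $\le2^{s-1}$ do not change.
\item \textup{(\cite[Theorem~1]{hof95})} If $q$ is anisotropic and $\dim q\le2^r<\dim p$, then $q_{L(p)}$ is anisotropic.
\item \textup{(\cite[Theorem~4.1]{km})} If $p$ and $q$ are anisotropic and $q_{L(p)}$ is isotropic, then $\dim q-i_1(q)\ge\dim p-i_1(p)$.
\end{enumerate}
\end{theorem}

From here to the end of Section \ref{isotropy}, $L$ has characteristic $0$. A bar denotes extension of scalars to an algebraic closure.

\subsection*{An oriented cohomology theory}
Let $\Lambda$ be the localization of $\Z[v]$ at the maximal ideal $(2,v)$. Let $G$ be the formal group law over $\Lambda$ of the Weierstrass curve with $a_1=v$, $a_3=1$ and $a_2=a_4=a_6=0$ \cite[IV.1]{sil}. Its $2$-series is $G(x,x)=x\,w(x)$, where
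\[
 w(x)=2-vx-7x^3+\cdots .
\]
The ring $R=\Lambda[[x]]/(w)$ is regular local of dimension two, with maximal ideal $\mm=(x,v)$. In $R$ we have
\[
 2=x\nu,\qquad \nu=v+7x^2+\cdots .
\]
So $(x,\nu)$ is also a regular system of parameters, and $2\in(v,x^3)$.

For a smooth quasi-projective variety $Y$ put $E(Y)=\Omega^*(Y)\otimes_{\mathbb L}\Lambda$. Here $\Omega^*$ is algebraic cobordism \cite{lm}, the Lazard ring $\mathbb L$ maps to $\Lambda$ via $G$, and we disregard the grading. The theory $E$ satisfies the projective bundle theorem, homotopy invariance and localization, and its value on a field is $\Lambda$. For a dominant morphism $Y\to Z$ of smooth varieties, restriction from $Y$ to the generic fiber is surjective on $E$. We call a class in $E(\bar Y)$ \textit{rational} if it comes from $E(Y)$.

Let $\iota\colon Q\to\PP^{d+1}$ be a smooth quadric of dimension $d\ge1$, and let $h=c_1(\OO(1))$. Since $\bar Q$ is cellular, the K\"unneth formula holds for it and $E(\bar Q)$ is a free $\Lambda$-module. A basis consists of the powers $h^j$ and the classes $l_j$ of $j$-dimensional linear subspaces for $0\le j<d/2$, together with the classes $l_\pm$ of the two families of maximal linear subspaces if $d$ is even. We have $hl_j=l_{j-1}$ and
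\begin{equation}\label{push}
 \iota_*(h^j)=h^{j+1}w(h),\qquad \iota_*(l_j)=h^{d+1-j},\qquad \iota_*(l_\pm)=h^{d/2+1}.
\end{equation}
Thus $\iota_*$ is injective on $E(\bar Q)$ for odd $d$, and has kernel $\Lambda(l_+-l_-)$ for even $d$.

\subsection*{K-theory of quadrics}
Let $p$ have dimension $2t+1$ or $2t+2$, with $t\ge1$, and let $P$ be its quadric. On $\bar P$ there are spinor bundles $\Sp_\pm$ of rank $2^{t-1}$, with exact sequences
\[
0\to\Sp_\mp(-1)\to\OO^{2^t}\to\Sp_\pm\to0
\]
(see \cite[Theorem~2.8]{ott}). They coincide if $\dim p$ is odd, and are interchanged by reflections if $\dim p$ is even.

Fix a linear subspace $\Pi\cong\PP^{t-1}$ of $\bar P$. If $\dim p$ is even, let $\Pi_\pm\cong\PP^t$ be the two linear subspaces of $\bar P$ containing $\Pi$. They are interchanged by a reflection that fixes $\Pi$ pointwise, and we identify them by this reflection. With $\eta=1-[\OO(-1)]$, the exact sequences give
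\begin{equation}\label{spinor}
 (2-\eta)([\Sp_+]+[\Sp_-])=2^{t+1}\ \text{ on }\bar P,\qquad (2-\eta)[\Sp_\pm]=2^t\ \text{ on }\Pi .
\end{equation}

Swan's bundle $\UU_P$ on $P$ carries an action of $C_0(p)$. For a $C_0(p)$-module $M$, the bundle $\UU_P\otimes_{C_0(p)}M$ has rank $\frac12\dim_LM$ and becomes a sum of spinor bundles over $\bar L$. If $p\in I^2(L)$ and $M$ is simple, only one of $\Sp_\pm$ occurs.

\begin{theorem}[\cite{swan,panin}]\label{swan}
The group $K_0(P)$ is generated by the $\OO(j)$ and the bundles $\UU_P\otimes_{C_0(p)}M$ with $M$ simple. If $X$ is the quadric of a second form $\varphi$ of dimension $\ge3$, then $K_0(X\times P)$ is generated by external products of classes on $X$ and $P$, together with the bundles $(\UU_X\boxtimes\UU_P)\otimes_BM$, where $B=C_0(\varphi)\otimes_LC_0(p)$ and $M$ is a simple $B$-module.
\end{theorem}

\section{Preliminary results}\label{preliminaries}

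Let $\ell(q)$ be the length of the semisimple algebra $C_0(q)$, that is, the maximal number of pairwise orthogonal non-zero idempotents in it. Length cannot decrease under an embedding of algebras. If $\dim q=2s+1$, then $\ell(q)=2^s/\ind q$. If $q\in I^2(L)$ and $\dim q=2s$, then also $\ell(q)=2^s/\ind q$.

\begin{lemma}\label{length}
For every form $q$ over $L$, the form $q\perp\qf{T}$ over $L(T)$ has length $\ell(q)$.
\end{lemma}
\begin{proof}
Let $C_i$ be the even or odd part of $C(q)$ according to the parity of $i$, and let $B=\bigoplus_{i\in\Z}C_iz^i$, with $z$ central and $z^2=-T$. Then $C_0(q\perp\qf T)\cong C(-Tq)$ is the central localization $B\otimes_{L[T^{\pm1}]}L(T)$. It suffices to show that a primitive idempotent $e\in C_0$ remains primitive there, hence that $eBe$ is a domain. Each $eC_j$ is a simple right $C_0$-module, because anisotropic vectors normalize $C_0$. Left multiplication by a non-zero element of $eC_ie$ is a non-zero homomorphism $eC_j\to eC_{i+j}$, so it is injective. Thus products of non-zero homogeneous elements of $eBe$ are non-zero, and $eBe$ is a domain.
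\end{proof}

Next we compare $E$ with K-theory. Let $A$ be the ring of Witt vectors of an algebraic closure of $\mathbb F_2(v)$. It is a complete discrete valuation ring with uniformizer $2$. We make it a $\Lambda$-algebra by sending $v$ to its Teichm\"uller lift.

\begin{lemma}\label{comparison}
There are isomorphisms of $A$-algebras $E(Y)\otimes_\Lambda A\cong K_0(Y)\otimes A$, compatible with pull-backs and field extensions, and an element $\xi\in2A^\times$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item On a projective variety, $A[h]=A[\eta]$, and $\xi-h$ is the product of $2-\eta$ with a fixed unit of $A[[\eta]]$.
\item The substitution $x\mapsto\xi$ defines a homomorphism $R\to A$, and $R/(x^s)\otimes_\Lambda A\cong A/2^sA$ for all $s$.
\item The preimage of $2^jA$ in $R$ is $x^jR$, and its preimage in $\Lambda$ is $2^j\Lambda$.
\end{enumerate}
\end{lemma}
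\begin{proof}
Over the residue field of $A$, the law $G$ has height one. So it is isomorphic there to the multiplicative law \cite{lazard}, and it is so over $A$ because a law of height one has a unique deformation \cite{lt}. Let $\theta\in A[[\eta]]$ be an isomorphism, so that $G(\theta(a),\theta(b))=\theta(a+b-ab)$. The theory $K_0$ is obtained from $\Omega^*$ by the multiplicative law \cite{lm}. An isomorphism of laws induces, by change of orientation, a multiplicative isomorphism of the associated theories (\cite[\S4.1]{lm}, \cite[Theorem~1.3]{vis19}). This gives the required isomorphisms, under which $h=\theta(\eta)$.

Put $\xi=\theta(2)$. Then (a) is clear. From $\theta(\eta)\,w(\theta(\eta))=\theta(\eta(2-\eta))$ we see that $w(\theta(\eta))$ is also a unit multiple of $2-\eta$. So $w(x)$ is a unit multiple of $\xi-x$ in $A[[x]]$, which gives (b). Part (c) follows by induction on $j$, since $R/(x)=\Lambda/2\Lambda$ embeds in $A/2A$.
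\end{proof}

Let $\varphi$ have dimension $2s+1\ge3$ and quadric $X$, and write $l=l_{s-1}$. By \eqref{push} we have $h^s=w(h)l$. Therefore
\[
 N(X):=E(\bar X)/\Lambda[h]\cong R/(x^s),\qquad f(h)l\mapsto f(x).
\]
The class $l_0$ of a point maps to $x^{s-1}$. The rational classes form a $\Lambda[h]$-module containing $\Lambda[h]$. So they are the preimage of $J(\varphi)/(x^s)$, for an ideal $J(\varphi)\supseteq(x^s)$ of $R$.

For $p\in I^2(L)$ of dimension $2t+2$, define a linear map $\lambda\colon E(\bar P)\to\Lambda$ by letting $\lambda(\beta)$ be the coefficient of $h^t$ in $\beta|_{\Pi_+}-\beta|_{\Pi_-}$. It vanishes on $\Lambda[h]$, and $\lambda(l_+)=\pm1$.

\begin{lemma}\label{divisibility}
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\dim\varphi$ is odd and $\ind\varphi=2^i$, then $J(\varphi)\subseteq(x^i)$.
\item If $p\in I^2(L)$ and $\beta\in E(\bar P)$ is rational, then $\lambda(\beta)\in(\ind p)\Lambda$.
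\end{enumerate}
\end{lemma}
\begin{proof}
By Theorem \ref{swan}, after tensoring with $A$ a rational class is the sum of an element of $A[h]$ and a combination of spinor bundles whose coefficients are divisible by the index. Now apply Lemma \ref{comparison}(c).
\end{proof}

\begin{defin}
A form $q$ of dimension $\ge3$ with quadric $Q$ is \textit{$E$-isotropic} if $l_0\in E(\bar Q)$ is rational. It is \textit{robust} if $\ell(q)\le2$ and $q$ is not $E$-isotropic.
\end{defin}

Robust forms are anisotropic. A form that is not robust stays so over every extension. Robustness is preserved by purely transcendental extensions and by unions of chains of fields, as these create no new rational classes and do not increase the length.

\begin{prop}\label{generic}
Let $q$ be a form over $L$ with $\dim q\geq 3$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The form $q$ is robust if and only if $q\perp\qf T$ is robust over $L(T)$.
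\item If $C_0(q)$ is a division algebra or a product of two division algebras, then $q$ is robust.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{length} we may assume $\ell(q)\le2$. Let $X$ be the quadric of $q\perp\qf T$ and let $i\colon Q_{L(T)}\to X$ be the inclusion. If $q$ is $E$-isotropic, then so is $q\perp\qf T$, by push-forward.

Suppose conversely that $q\perp\qf T$ is $E$-isotropic. The complement of $Q_{L(T)}$ in $X$ is the generic fiber of the morphism $-q$ from an affine space to $\mathbb A^1$, so its $E$-group is generated by $1$. Also $E(Q)\to E(Q_{L(T)})$ is onto. By localization, every class on $X$ has the form $c+i_*\beta$ with $c\in\Lambda$ and $\beta\in E(Q)$. Since $l_0$ vanishes at the generic point, there is a rational $\beta\in E(\bar Q)$ with $i_*\beta=l_0$. Pushing forward to projective space gives $\iota_*(\beta-l_0)=0$.

If $\dim q$ is odd, it follows that $\beta=l_0$. The same holds if $\dim q$ is even and $q\notin I^2(L)$, because then the Galois group fixes $\beta-l_0$ and changes the sign of $l_+-l_-$. So $q$ is $E$-isotropic in these cases.

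Now let $q\in I^2(L)$, with $\dim q=2s\geq4$ and $\ind q=2^{s-1}$. We derive a contradiction. The form $q$ is split by an extension of degree dividing $2^{s-1}$, so $2^{s-1}l_+$ is rational. By Lemma \ref{divisibility}(b), there is $b\in\Lambda$ such that the rational class $\beta'=\beta-2^{s-1}b\,l_+$ satisfies $\lambda(\beta')=0$. Over $A$ we have
\[
\beta'\in A[h]+2^{s-1}\bigl(c_+[\Sp_+]+c_-[\Sp_-]\bigr)
\]
for some $c_\pm\in A$. By symmetry $\lambda[\Sp_-]=-\lambda[\Sp_+]$, and this value is non-zero because $\lambda\ne0$. Hence $c_+=c_-$. By \eqref{spinor} with $t=s-1$,
\[
 2^{s-1}([\Sp_+]+[\Sp_-])=\frac{2^{2s-1}}{2-\eta}=\sum_{j=0}^{2s-2}2^{2s-2-j}\eta^j\in A[h].
\]
So $\beta'\in A[h]$, and $i_*\beta'$ vanishes in $N(X)\otimes_\Lambda A$. By Lemma \ref{comparison} it vanishes in $N(X)$. Since $i_*l_+=l$, this says that $x^{s-1}\equiv2^{s-1}b=x^{s-1}\nu^{s-1}b\pmod{x^s}$. Thus $1\in(x,\nu^{s-1})$, which is false because $s\ge2$.

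This proves (a), and also (b) for $q\in I^2(L)$. If $\dim q$ is odd, (b) follows from Lemma \ref{divisibility}(a). In the remaining case $\ell(q)=1$, and we apply the odd case to $q\perp\qf T$.
\end{proof}

\section{Isotropy over function fields of quadrics}\label{isotropy}

The following theorem resembles Merkurjev's index reduction theorem. It does not assume that $p$ is larger than $\varphi$.

\begin{theorem}\label{key}
Let $\varphi$ be a robust form of odd dimension over $L$, and let $p$ be a form over $L$ with $\dim p\ge9$. If $\varphi_{L(p)}$ is $E$-isotropic, then the $L$-algebra $C_0(p)$ embeds in $C_0(\varphi)$.
\end{theorem}
\begin{proof}
Let $\dim\varphi=2s+1$, and let $\dim p$ be $2t+1$ or $2t+2$, so that $t\ge4$. Let $X$ and $P$ be the quadrics. We keep the letter $h$ for $X$, and write $y$ for $c_1(\OO(1))$ on $P$ and its ambient space. By Lemma \ref{divisibility}(a) we have $J(\varphi)\subseteq(x^{s-1})$. As $x^{s-1}\notin J(\varphi)$, it follows that
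\begin{equation}\label{J}
 J(\varphi)\subseteq x^{s-1}\mm\subseteq(v,x^s).
\end{equation}

Lift to $X\times P$ a class on $X_{L(p)}$ that becomes $l_0$ over the algebraic closure. This gives a rational class $\alpha\in E(\bar X)\otimes E(\bar P)$. Let $\tilde\alpha$ be its image in $N(X)\otimes E(\bar P)$, and write
\[
 \tilde\alpha|_\Pi=\sum_{j=0}^{t-1}a_jy^j,\qquad a_j\in R\ \text{ well defined modulo }x^s.
\]
Restriction to the generic point of $\bar P$ and restriction to a closed point both give the coefficient of $1$ in the basis of $E(\bar P)$. So we may take $a_0=x^{s-1}$.

\smallskip
\textit{Step 1: $x^3a_3\notin(v,x^s)$.}
Since $\dim P\ge7$, the basis of $E(\bar P)$ consists of $1,y,y^2,y^3$ and classes of codimension $\ge4$. The latter vanish on a $\PP^3\subseteq\Pi$, and by \eqref{push} their push-forwards to the ambient space of $P$ are divisible by $y^5$. The coefficient of $y^4$ in $(1\times\iota)_*\alpha$ is a rational class on $X$. Its image in $N(X)$ is the coefficient of $y^3$ in $w(y)\sum a_jy^j$. Hence
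\[
 2a_3-va_2-7a_0\in J(\varphi).
\]
By \eqref{J}, $2a_3\equiv7x^{s-1}\not\equiv0$ modulo $(v,x^s)$. As $2\in(v,x^3)$, the claim follows.

\smallskip
\textit{Step 2: the constraint from K-theory.}
Let $B=C_0(\varphi)\otimes_LC_0(p)$. It has one simple module if $p\notin I^2(L)$, and two of the same dimension if $p\in I^2(L)$. Write this dimension as $2^{s+t+e}$, with $e\ge0$. For a simple module $M$, the bundle $(\UU_X\boxtimes\UU_P)\otimes_BM$ has rank $2^{s+t+e-2}$. So over $\bar L$ it is a sum of $2^e$ external products of spinor bundles, and these are all equal if $p\in I^2(L)$. External products of classes defined over $L$ vanish modulo $2^{s-1}$ in
\[
N(X)\otimes E(\bar P)\otimes A=(A/2^sA)\otimes K_0(\bar P),
\]
because $J(\varphi)\subseteq(x^{s-1})$. Theorem \ref{swan} therefore gives $c_\pm\in A$ with
\begin{equation}\label{shape}
 \tilde\alpha\equiv c_+[\Sp_+]+c_-[\Sp_-]\pmod{2^{s-1}},\qquad c_++c_-\in2^eA,
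\end{equation}
and with $c_\pm\in2^eA$ if $p\in I^2(L)$.

By \eqref{spinor} and Lemma \ref{comparison}(a), both $[\Sp_\pm]$ restrict on $\Pi$ to the same unit multiple of $2^t/(\xi-y)$. The coefficient of $y^j$ in this class lies in $2^{t-1-j}A$. Lemma \ref{comparison}(c) now gives
\begin{equation}\label{aj}
 a_j\in(x^{s-1},\,x^{e+t-1-j})\qquad(0\le j\le t-1).
\end{equation}
If $e+t>s$, then $x^3a_3\in(x^s)$, contrary to Step 1. So $e+t\le s$.

\smallskip
\textit{Step 3: the embedding.}
Since $e+t\le s$, a direct sum of simple $B$-modules can be chosen to have dimension $2^{2s}$. Such a module is free of rank one over $C_0(\varphi)$, so it yields a homomorphism $C_0(p)\to C_0(\varphi)^{\mathrm{op}}\cong C_0(\varphi)$. This is injective if $p\notin I^2(L)$, as $C_0(p)$ is then simple. If $p\in I^2(L)$ and $e+t<s$, we can use both simple modules, and again we get an embedding. It remains to exclude the case
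\[
 p\in I^2(L),\qquad e+t=s.
\]
In this case one factor of $C_0(p)$, which has degree $2^t$, embeds in $C_0(\varphi)$. It therefore has length $\le2$, and $\ind p\ge2^{t-1}\geq4$.

\smallskip
\textit{Step 4: the remaining case.}
Write $\tilde\alpha|_{\Pi_\pm}=\sum_{j<t}a_jy^j+a_\pm y^t$ with $a_\pm\in R$. By \eqref{shape},
\begin{equation}\label{one}
 a_{t-1},\,a_+,\,a_-\in(x^e).
\end{equation}
By \eqref{shape} and the second identity in \eqref{spinor}, $(\xi-y)\tilde\alpha|_\Pi$ vanishes modulo $2^{s-1}$. Thus
\begin{equation}\label{two}
 xa_j\equiv a_{j-1}\pmod{x^{s-1}}\qquad(1\le j\le t-1).
\end{equation}
The sum $\tilde\alpha|_{\Pi_+}+\tilde\alpha|_{\Pi_-}$ is congruent to $(c_++c_-)([\Sp_+]+[\Sp_-])|_{\Pi_+}$ modulo $2^{s-1}$. By the first identity in \eqref{spinor}, its product with $\xi-y$ vanishes modulo $2^{s-1}$. The coefficient of $y^t$ gives $x(a_++a_-)\equiv2a_{t-1}\pmod{x^{s-1}}$. Dividing by $x$, we get
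\begin{equation}\label{three}
 a_++a_-\equiv\nu a_{t-1}\pmod{x^{s-2}}.
\end{equation}

To control the difference $a_+-a_-$, let $\gamma=(1\otimes\lambda)(\alpha)\in E(\bar X)$, and write $\gamma=f(h)+g(h)l$. Then $g(x)\equiv a_+-a_-\pmod{x^s}$. Push $\alpha$ forward along the embedding $\iota\colon X\to\PP^{2s}$. We obtain $(\iota\times1)_*\alpha=\sum h^j\otimes\beta_j$ with rational classes $\beta_j\in E(\bar P)$. By Lemma \ref{divisibility}(b), the class
\[
 h\,w(h)f(h)+h^{s+1}g(h)=\iota_*\gamma=\sum\lambda(\beta_j)h^j
\]
is divisible by $4$ in $\Lambda[h]/(h^{2s+1})$. Hence $x^{s+1}g(x)\in(\nu^2,x^{2s+1})$ in $R$. As $x$ is not a zero divisor modulo $\nu^2$, we conclude that
\begin{equation}\label{four}
 a_+-a_-\in(\nu^2,x^s).
\end{equation}

Subtracting \eqref{four} from \eqref{three} and using $2=x\nu$ gives $\nu(xa_--a_{t-1})\in(\nu^2,x^{s-2})$. So $xa_--a_{t-1}\in(\nu,x^{s-2})$. Since $e+1\le s-2$, it follows from \eqref{one} that
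\[
 a_{t-1}\in(x^e)\cap(\nu,x^{e+1})=x^e\mm .
\]
Finally, \eqref{two} gives $x^3a_3\equiv x^{t-1}a_{t-1}\pmod{x^s}$, and $x^{t-1}a_{t-1}\in x^{s-1}\mm\subseteq(v,x^s)$. This contradicts Step 1.
\end{proof}

We will apply the theorem through the next proposition.

\begin{prop}\label{persist}
Let $q$ be a robust form over $L$ and let $\dim p\ge9$. If $p$ is not robust, or if $\dim p>\dim q$, then $q_{L(p)}$ is robust.
\end{prop}
\begin{proof}
First suppose that $p$ is not robust. If $\dim q$ is even, Proposition \ref{generic}(a) lets us replace $L$ by $L(T)$ and $q$ by $q\perp\qf T$. So we may assume that $\dim q$ is odd. By Proposition \ref{generic}(b), the simple factors of $C_0(p)$ are not division algebras. Hence $\ell(q_{L(p)})=\ell(q)\le2$ by Theorem \ref{classical}(a).

Assume that $q_{L(p)}$ is $E$-isotropic. By Theorem \ref{key} we have $\ell(p)\le\ell(q)\le2$, so $p$ must be $E$-isotropic. As in the proof of that theorem, there is a rational class $\alpha$ on $\bar Q\times\bar P$ whose restriction over a point of $\bar P$ is $l_0$. The push-forward of $\alpha\cdot(1\times l_0)$ to $\bar Q$ is then rational and equal to $l_0$. This contradicts the robustness of $q$.

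Now suppose that $\dim p>\dim q$. If $q\in I^2(L)$ has dimension $2s$, then $\ind q=2^{s-1}$. This index does not change over $L(p)$, and we apply Proposition \ref{generic}(b).

Otherwise put $\varphi=q$ if $\dim q$ is odd. If $\dim q$ is even, put $\varphi=q\perp\qf T$ and work over $L(T)$. Then $\varphi$ is robust of dimension $2s+1\le\dim p$. By Theorem \ref{classical}(a), its index remains $\ge2^{s-1}$ over the function field of $p$. By Theorem \ref{key} and Proposition \ref{generic}(a), it is enough to see that $C_0(p)$ does not embed in $C_0(\varphi)$. This is clear if $\dim p>\dim\varphi$. If $\dim p=\dim\varphi$, then $\dim q$ is even, and an embedding would be an isomorphism $C_0(p)_{L(T)}\cong C(-Tq)$. But the Brauer class of $C(-Tq)$ is $[C(q)]+(-T,\disc q)$, which is ramified at $T$ because $q\notin I^2(L)$.
\end{proof}

\section{The main construction}\label{construction section}

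We use the following variant of the towers in \cite{merkurjev,hof94,cas25}.

\begin{const}\label{construction}
Let $k$ be a field. Suppose that over each extension of $k$ certain forms of dimension $\ge3$ are declared to be \textup{marked}, in such a way that marked forms stay marked under field extension. Put $F_0=k$. Let $F_{j+1}$ be the free compositum over $F_j(T_j)$ of the function fields of all marked forms over $F_j$. Let $F=\bigcup_jF_j$.
\end{const}

Call a property of forms \textit{stable} if it is preserved by the extensions $L(T)/L$, by the extensions $L(p)/L$ with $p$ marked over $L$, and by unions of chains of fields. Adjoining the function fields one at a time in a well-ordering shows that a stable property which holds over $F_j$ or $F_j(T_j)$ holds over all later $F_i$ and over $F$. The next lemma follows at once.

\begin{lemma}\label{tower}
In Construction \ref{construction} the following hold.
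\begin{enumerate}[label=\textup{(\alph*)}]
\item Marked forms over $F_j$ are isotropic over $F$. So every anisotropic form over $F$ comes from an unmarked anisotropic form over some $F_j$.
\item Let $q$ be a form over $F_j$. If $q\perp\qf{-T_j}$ has, over $F_j(T_j)$, a stable property that implies anisotropy, then $q_F$ is not universal.
\end{enumerate}
\end{lemma}

Our second construction takes unions of the sets $\AU$. It is a version for arbitrary families of Kula's realization of products of quadratic form schemes \cite{kula}.

\begin{prop}\label{glue}
Let $(K_i)_{i\in I}$ be a non-empty family of extensions of a field $k_0$, none of them quadratically closed. There is an extension $F$ of $k_0$ with $\AU(F)=\bigcup_i\AU(K_i)$ and $u(F)=\sup_iu(K_i)$.
\end{prop}
\begin{proof}
Choose an infinite cardinal $\kappa\ge|\prod_iK_i|$ and a divisible ordered abelian group $\Gamma$ with $|\Gamma|>\kappa$. The Hahn series field $K_i'=K_i((\Gamma))$ is henselian with divisible value group. So it has the same square classes and the same anisotropic forms as $K_i$. Its transcendence degree over any subfield of cardinality $\le\kappa$ exceeds $\kappa$.

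Let $L_0$ be generated over $k_0$ by indeterminates $Y_a$, one for each $a\in\prod_iK_i^\times$. Embed $L_0$ in $K_i'$ by $Y_a\mapsto a_iz_a^2$, where the $z_a\in K_i'$ are algebraically independent over $K_i$.

Suppose that a field $L$ of cardinality $\le\kappa$ is embedded in every $K_i'$, and that an anisotropic form $p$ over $L$ is isotropic over every $K_i'$. Then each embedding extends to $L(p)$. This is clear if $\dim p=2$. Otherwise $p$ is isotropic over a finitely generated extension $L'\subseteq K_i'$ of $L$. The purely transcendental extension $L'(p)$ then embeds in $K_i'$ over $L'$.

Starting from $L_0$, repeat this step transfinitely until all such forms over the current field have become isotropic, and do this countably many times. The cardinality stays $\le\kappa$. We obtain a field $F$, embedded in every $K_i'$, with two properties:
\begin{enumerate}
\item a form over $F$ is isotropic if and only if it is isotropic over every $K_i'$;
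\item the map $F^\times\to\prod_iK_i'^\times/K_i'^{\times2}$ is onto.
\end{enumerate}
Hence a form over $F$ is universal if and only if it is universal over every $K_i'$. By (2), any family of forms of equal dimension over the fields $K_i'$ comes from one form over $F$. Any form of dimension $\geq2$ over one $K_i'$ belongs to a family whose other members are isotropic, and thus universal. Since no $K_i$ is quadratically closed, $1$ lies in none of the sets $\AU$, and both formulas follow.
\end{proof}

\section{Proof of the main theorem}\label{proof}

We start with the restrictions. They are elementary, and in part go back to \cite{gvg}.

\begin{prop}\label{necessity}
For every field $F$, the pair $(S,u)=(\AU(F),u(F))$ satisfies one of the conditions \textup{(i)}, \textup{(ii)}, \textup{(iii)} of the Main Theorem.
\end{prop}
\begin{proof}
If $1\in S$, then $F$ is quadratically closed, so $S=\{1\}$ and $u=1$. Assume $1\notin S$.

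An odd-dimensional form $q$ that represents its signed discriminant $d$ can be written $q_0\perp\qf d$ with $q_0\in I^2(F)$. Suppose $q$ is universal. If $\dim q=3$, then $q_0$ is hyperbolic. If $\dim q=5$, then $q$ is a neighbor of a $3$-fold Pfister form, and universality forces this Pfister form to be isotropic. In both cases $q$ is isotropic. So $3,5\notin S$, which settles the case $u=\infty$.

Let $u<\infty$, so that $u=\max S$. Let $r\ge1$ be maximal such that there is an anisotropic $r$-fold Pfister form. Such a form is universal, so $2^r\in S$. If $r\ge3$, then (iii) holds. If $r=1$, then $u=2$ and $S=\{2\}$.

Let $r=2$. Then $I^3(F)=0$, so all forms in $I^2(F)$ of positive dimension are universal. By the decomposition above, an anisotropic form of odd dimension $\ge3$ cannot represent its signed discriminant. Thus $S$ consists of even numbers, and (ii) holds if $u\le6$. If $u\ge8$, take an anisotropic $7$-dimensional form $q$ with signed discriminant $d$. Then $q\perp\qf{-d}\in I^2(F)$ is anisotropic and universal. So $8\in S$ and (iii) holds.
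\end{proof}

For the converse, fix an algebraically closed field $k_0$ of characteristic $0$. By Proposition \ref{glue}, we mainly need to realize sets with at most two elements.

\begin{theorem}\label{above}
For $r\ge3$ and $n>2^r$, there is an extension $F$ of $k_0$ with $\AU(F)=\{2^r,n\}$ and $u(F)=n$.
\end{theorem}
\begin{proof}
Let $k=k_0(z_1,\dots,z_n)$, with indeterminates $z_i$. Mark all forms of dimension $>n$, and all forms of dimension $>2^r$ that are not robust. Let $F$ be given by Construction \ref{construction}. Marked forms have dimension $\ge9$. By Theorem \ref{classical}(b) and Proposition \ref{persist}, the following two properties are stable:
\begin{center}
being anisotropic of dimension $\le2^r$;\qquad being robust of dimension $\le n$.
\end{center}

The form $\qf{z_1,\dots,z_n}$ has length $1$ by Lemma \ref{length}, so it is robust by Proposition \ref{generic}(b). It therefore stays anisotropic over $F$. Hence $u(F)=n$ and $n\in\AU(F)$.

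The Pfister form $\pi=\qf{\qf{z_1,\dots,z_r}}$ also stays anisotropic over $F$. Since $\pi\in I^3(k)$, the algebra $C_0(\pi)$ is split, and $\ell(\pi)>2$. So $\pi\perp\qf{-a}$ is marked for all $j$ and all $a\in F_j^\times$. Thus $\pi_F$ is universal, and $2^r\in\AU(F)$.

Finally, let $q$ be an unmarked anisotropic form over $F_j$ with $\dim q\ne2^r,n$. If $\dim q<2^r$, then $q\perp\qf{-T_j}$ is anisotropic of dimension $\le2^r$. Otherwise $2^r<\dim q<n$ and $q$ is robust. Then $q\perp\qf{-T_j}$ is robust of dimension $\le n$, by Proposition \ref{generic}(a). In either case $q_F$ is not universal, by Lemma \ref{tower}.
\end{proof}

The next theorem needs a separate argument in dimension $7$, where Proposition \ref{persist} does not suffice.

\begin{lemma}\label{seven}
Let $\psi$ be an anisotropic $7$-dimensional form over $L$ with $\ind\psi=4$. Let $p$ be an $8$-dimensional form such that $p_{L(\psi)}$ is isotropic. Then $\psi_{L(p)}$ is anisotropic.
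\end{lemma}
\begin{proof}
Suppose not. Then $p$ is anisotropic. The index of $\psi$ is still $4$ over $L(\psi)$, so $i_1(\psi)=1$. Applying Theorem \ref{classical}(c) in both directions gives $i_1(p)=2$. The only splitting pattern in dimension $8$ that begins with $2$ is $(2,2)$; see \cite{hof98} or \cite[Section~7]{vis04}. So the anisotropic part of $p_{L(p)}$ is similar to a $2$-fold Pfister form. It follows that $p\in I^2(L)$, and that $\ind p=2$ by Theorem \ref{classical}(a).

Let $L'$ be the function field of the conic associated with the Brauer class of $C(p)$. Then $p_{L'}$ is similar to a $3$-fold Pfister form. If it were hyperbolic, $p$ would be divisible by a $2$-fold Pfister form and would have index $1$. So $p_{L'}$ is anisotropic. It becomes hyperbolic over $L'(\psi)$, so by the subform theorem $\psi_{L'}$ is similar to a subform of $p_{L'}$ of codimension one. Hence $\ind\psi_{L'}=1$. This is impossible, since the index drops by at most a factor $2$ over $L'$.
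\end{proof}

\begin{theorem}\label{below}
Let $n\ge6$, and let $N$ be either $\infty$ or a power of two larger than $n$. There is an extension $F$ of $k_0$ with $u(F)=N$ and $\AU(F)=\{n,N\}\setminus\{\infty\}$.
\end{theorem}
\begin{proof}
Write $n=2s$ or $n=2s+1$. Let $k'$ be an extension of $k_0$ with a $2s$-dimensional form $\psi_0\in I^2(k')$ of index $2^{s-1}$; see \cite{merkurjev} or \cite[\S38]{ekm}. Let $k=k'(T)$. Put $\psi=\psi_0$ if $n$ is even, and $\psi=\psi_0\perp\qf T$ if $n$ is odd. Then $\ind\psi=2^{s-1}$, and $\psi$ is robust by Proposition \ref{generic}.

Mark a form $p$ over $L$ if $\dim p>N$, or if $\dim p>n$ and $p_{L(\psi)}$ is isotropic. Let $F$ be given by Construction \ref{construction}.

Marked forms have dimension $\ge2s+1$, so $\psi$ keeps its index throughout the tower. It also stays anisotropic. For even $n$ this follows from the value of the index. For odd $n\ge9$ it follows from Proposition \ref{persist}. For $n=7$ it follows from Theorem \ref{classical}(b) and Lemma \ref{seven}. Each form $\psi\perp\qf{-a}$ with $a\in F_j^\times$ is marked. Hence $\psi_F$ is universal, and $n\in\AU(F)$.

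Moreover $i_1(\psi_{F_j})=1$ for all $j$. Indeed, over $F_j(\psi)$ the index of $\psi$ is $2^{s-1}$ if $n$ is odd, and at least $2^{s-2}$ if $n$ is even. In both cases the anisotropic part has dimension at least $n-2$.

Call a form $q$ over $L$ \textit{good} if $\dim q\le N$ and $q_{L(\psi)}$ is anisotropic. This property is stable. For marked forms of dimension $>N$ this is Theorem \ref{classical}(b). For any other marked form $p$, the field $L(p)(\psi)$ is purely transcendental over $L(\psi)$. If $q$ is good over $F_j$ and $\dim q<N$, then $q\perp\qf{-T_j}$ is good over $F_j(T_j)$. So there are good forms over $F$ of every finite dimension $\le N$. Thus $u(F)=N$, and $N\in\AU(F)$ if $N$ is finite.

Now let $q$ be an unmarked anisotropic form over $F_j$ with $\dim q\ne n,N$. If $\dim q>n$, then $q$ is good because it is unmarked. If $\dim q<n$, then $q$ is good by Theorem \ref{classical}(c), since $i_1(\psi_{F_j})=1$. In both cases $q\perp\qf{-T_j}$ is good, and $q_F$ is not universal by Lemma \ref{tower}.
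\end{proof}

\begin{proof}[Proof of the Main Theorem]
The conditions are necessary by Proposition \ref{necessity}. For sufficiency, let $k_0$ be an algebraic closure of the given field of characteristic $0$. We use three further kinds of extensions of $k_0$.
\begin{enumerate}[label=(\alph*)]
\item The field $k_0((z_1))\cdots((z_r))$ has $\AU=\{2^r\}$ and $u=2^r$, for $r\ge0$ \cite[Section~2]{cas23}.
\item The field $k_0(T_0,T_1,\dots)$ has $\AU=\emptyset$ and $u=\infty$. Indeed, an anisotropic form does not represent an indeterminate that does not occur in it.
\item Start with an extension of $k_0$ carrying a $6$-dimensional form in $I^2$ of index $4$, and apply Construction \ref{construction}, marking all forms of dimension $>6$. The resulting field has $u=6$ by Theorem \ref{classical}(a). It has $2\notin\AU$ by Theorem \ref{classical}(b) and Lemma \ref{tower}. So $\AU=\{4,6\}$ by Proposition \ref{necessity}.
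\end{enumerate}

In case (i), each $n\in S$ is the only element of $\AU(K)$ for some extension $K$ of $k_0$. This follows from (a) if $n=2,4$, and from Theorem \ref{below} with $N=\infty$ if $n\ge6$. Apply Proposition \ref{glue} to these fields and the field in (b).

Case (ii) follows from (a), (c) and Proposition \ref{glue}.

In case (iii), fix $2^r\in S$ with $r\ge3$. For each $n\in S$ there is an extension $K$ of $k_0$ with $n\in\AU(K)\subseteq\{n,2^r\}$ and $u(K)\le\max S$. We use (a) if $n\in\{2,4,2^r\}$, Theorem \ref{below} if $6\le n<2^r$, and Theorem \ref{above} if $n>2^r$. Proposition \ref{glue} completes the proof.
\end{proof}

\section{Consequences and examples}\label{examples}

Forgetting the $u$-invariant in the Main Theorem gives the following.

\begin{cor}
A set $S$ of positive integers equals $\AU(F)$ for some field $F$ if and only if $S=\{1\}$ or $S\cap\{1,3,5\}=\emptyset$. In particular, for each positive integer $n\ne3,5$ there is a field with $\AU(F)=\{n\}$.
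\end{cor}

Keeping only the two ends of $\AU(F)$, we find that the known restrictions on $m(F)$ and $u(F)$ are the only ones.

\begin{cor}
Let $m$ and $u$ be positive integers or $\infty$, with $(m,u)\ne(1,1)$. There is a field $F$ with $m(F)=m$ and $u(F)=u$ if and only if $m\notin\{1,3,5\}$, $u\notin\{3,5,7\}$, and either $u=\infty$ or $m\le2^r\le u$ for some $r$.
\end{cor}
\begin{proof}
Necessity can be read off from (i)--(iii). Conversely, if $u=\infty$, take $S=\{m\}\setminus\{\infty\}$. If $u<\infty$, take $S=\{m,2^r,u\}$, where $2^r$ is the largest power of two not exceeding $u$.
\end{proof}

\begin{example}[Fields with $\AU(F)=\{8,n\}$]
Let $n\ge9$, and let $F$ be the field constructed in Theorem \ref{above} for $r=3$. All $4$-fold Pfister forms are marked, so $I^4(F)=0$. The field has anisotropic forms of every dimension up to $n$, but only those of dimension $8$ or $n$ can be universal. In contrast, if $I^3(F)=0$ and $u(F)\ge8$, then $\AU(F)$ contains both $4$ and $8$ and no odd number, by the proof of Proposition \ref{necessity}.
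\end{example}

\begin{remark}
The last remark of \cite{cas25} asks for the $u$-invariant of the fields given by \cite[Construction~3.1]{cas25}. That construction is Construction \ref{construction} with the forms $\psi\perp\qf{-a}$ marked. As in the proof of Theorem \ref{below}, anisotropy over $L(\psi)$ is then a stable property. So $\qf{T_0,\dots,T_j}$ is anisotropic over $F$ for every $j$, and these fields all have $u(F)=\infty$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{cas23} C. Cassady, \emph{Universal quadratic forms over semi-global fields}, arXiv:2309.00689.

\bibitem{cas25} C. Cassady, \emph{On possible values of the $m$-invariant}, arXiv:2505.05610.

\bibitem{cm} A. Chapman and K. McKinnie, \emph{The $m$-invariant of fields of characteristic 2}, arXiv:2609.30502.

\bibitem{ekm} R. Elman, N. Karpenko, and A. Merkurjev, \emph{The algebraic and geometric theory of quadratic forms}, Amer. Math. Soc. Colloq. Publ. 56, 2008.

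\bibitem{gvg} N. Gesqui\`ere and J. Van Geel, \emph{Note on universal quadratic forms}, Bull. Soc. Math. Belg. S\'er. B 44 (1992), 193--205.

\bibitem{hof94} D. W. Hoffmann, \emph{On 6-dimensional quadratic forms isotropic over the function field of a quadric}, Comm. Algebra 22 (1994), 1999--2014.

\bibitem{hof95} D. W. Hoffmann, \emph{Isotropy of quadratic forms over the function field of a quadric}, Math. Z. 220 (1995), 461--476.

\bibitem{hof98} D. W. Hoffmann, \emph{Splitting patterns and invariants of quadratic forms}, Math. Nachr. 190 (1998), 149--168.

\bibitem{izh} O. T. Izhboldin, \emph{Fields of $u$-invariant 9}, Ann. of Math. 154 (2001), 529--587.

\bibitem{kar11} N. A. Karpenko, \emph{Fields of $u$-invariant 11}, preprint.

\bibitem{karany} N. A. Karpenko, \emph{Fields of any $u$-invariant but a 2-power minus 1 or 3}, preprint, \url{https://sites.ualberta.ca/~karpenko/publ/u1or3-02.pdf}.

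\bibitem{km} N. Karpenko and A. Merkurjev, \emph{Essential dimension of quadrics}, Invent. Math. 153 (2003), 361--372.

\bibitem{kula} M. Kula, \emph{Fields and quadratic form schemes}, Ann. Math. Sil. 1(13) (1985), 7--22.

\bibitem{lam} T. Y. Lam, \emph{Introduction to quadratic forms over fields}, Grad. Stud. Math. 67, Amer. Math. Soc., 2005.

\bibitem{ls} A. Lavrenov and P. Sechin, \emph{Invertible Morava motives in quadrics}, arXiv:2504.20029.

\bibitem{lazard} M. Lazard, \emph{Sur les groupes de Lie formels \`a un param\`etre}, Bull. Soc. Math. France 83 (1955), 251--274.

\bibitem{lm} M. Levine and F. Morel, \emph{Algebraic cobordism}, Springer, 2007.

\bibitem{lt} J. Lubin and J. Tate, \emph{Formal moduli for one-parameter formal Lie groups}, Bull. Soc. Math. France 94 (1966), 49--59.

\bibitem{merkurjev} A. S. Merkurjev, \emph{Simple algebras and quadratic forms}, Izv. Akad. Nauk SSSR Ser. Mat. 55 (1991), 218--224.

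\bibitem{ott} G. Ottaviani, \emph{Spinor bundles on quadrics}, Trans. Amer. Math. Soc. 307 (1988), 301--316.

\bibitem{panin} I. A. Panin, \emph{On the algebraic K-theory of twisted flag varieties}, K-Theory 8 (1994), 541--585.

\bibitem{sil} J. H. Silverman, \emph{The arithmetic of elliptic curves}, 2nd ed., Springer, 2009.

\bibitem{swan} R. G. Swan, \emph{K-theory of quadric hypersurfaces}, Ann. of Math. 122 (1985), 113--153.

\bibitem{vis04} A. Vishik, \emph{Motives of quadrics with applications to the theory of quadratic forms}, Lecture Notes in Math. 1835, Springer, 2004, 25--101.

\bibitem{vis07} A. Vishik, \emph{Generic points of quadrics and Chow groups}, Manuscripta Math. 122 (2007), 365--374.

\bibitem{vis09} A. Vishik, \emph{Fields of $u$-invariant $2^r+1$}, in Algebra, arithmetic, and geometry, Vol. II, Progr. Math. 270, Birkh\"auser, 2009, 661--685.

\bibitem{vis19} A. Vishik, \emph{Stable and unstable operations in algebraic cobordism}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019), 561--630.

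\end{thebibliography}

\end{document}
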